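\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\sc The Skyrmion Gap of the Coulomb Quantum Hall Ferromagnet\\ derived from Representability Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

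\begin{document}
\maketitle

\begin{abstract}
Sondhi, Karlhede, Kivelson and Rezayi predicted in 1993 that Coulomb-interacting electrons in the spin-degenerate lowest Landau level have the charge gap $\frac12\sqrt{\pi/2}\,e^2/\ell$ at filling factor one. We prove this prediction. The lower bound holds for all many-body states. It follows from two-particle representability conditions and a Landau level version of the Fefferman--de la Llave identity.
\end{abstract}

\noindent 2020 Mathematics Subject Classification: Primary 81V70; Secondary 81V74, 33C45.

\noindent Keywords and Phrases: quantum Hall ferromagnet, skyrmion, charge gap, correlation inequality, representability.

\section{Introduction}

Consider $N$ electrons with spin $\frac12$ on a square torus pierced by $M$ quanta of a constant magnetic field. We set the magnetic length $\ell$ and the charge $e$ equal to one, so that the torus has area $2\pi M$. In a strong field the electrons are described by the Hamiltonian
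\begin{equation}\label{HN}
H_M^{(N)}:=\Pi\sum_{1\le i<j\le N}V_M(r_i-r_j)\,\Pi ,
\end{equation}
where $\Pi$ projects onto the antisymmetric wave functions with all particles in the lowest Landau level \cite{YHL}. The potential $V_M$ is the periodization, with mean value zero, of
\[
V(r)=|r|^{-2\sigma},\qquad 0<\sigma<1 .
\]
The Coulomb interaction is the case $\sigma=\frac12$. We denote the ground state energy by $E_M^{(N)}$ and study the charge gap at filling factor $N/M=1$,
\begin{equation}\label{gap}
\Delta_M:=E_M^{(M+1)}+E_M^{(M-1)}-2E_M^{(M)} .
\end{equation}
Because of the spin, the Landau level is only half filled at $N=M$. Any gap is therefore produced by the interaction, and the problem has no small parameter.

For $N=M$ the fully polarized Slater determinant is a ground state. If only states of maximal spin are admitted for $N=M\pm1$ as well, the Coulomb gap comes out as $\sqrt{\pi/2}$, see \cite{KH}. Rezayi \cite{Rez} observed numerically that the true ground states have much smaller spin. Building on \cite{LK}, Sondhi, Karlhede, Kivelson and Rezayi \cite{SKKR} explained this by charged spin textures, called skyrmions. From an effective classical field theory and the Belavin--Polyakov bound \cite{BP} they predicted that the Coulomb gap is $\frac12\sqrt{\pi/2}$.

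The trial states of \cite{FBCM,Moon,MFB} show that this value is an upper bound. The prediction thus amounts to the claim that no correlated state has lower energy. This is known for a contact interaction, for which skyrmions are exact zero modes \cite{MFB}. For the Coulomb interaction we know of no earlier proof of it, nor of any positive lower bound on $\Delta_M$ that is uniform in $M$. We prove the following.

\begin{thm}\label{main}
Let $\eps:=2^{-1-\sigma}\sigma\,\Gamma(1-\sigma)$. Then $\lim_{M\to\infty}\Delta_M=2\eps$. In particular, for the Coulomb interaction,
\[
\lim_{M\to\infty}\Delta_M=\frac12\sqrt{\frac\pi2}\,.
\]
\end{thm}

The lower bound is a special case of a correlation inequality. Let $Q=N-M\ne0$ be the excess charge and $K$ the number of reversed spins. After an affine function of $N$ is subtracted, the Hamiltonian obeys
\begin{equation}\label{intro}
H_M\ \ge\ |Q|\left\{\eps+c\Big(\frac{|Q|}{|Q|+K}\Big)^{\sigma}-C\Big(\frac{|Q|}{M}\Big)^{\sigma}\right\}.
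\end{equation}
Here and below, $c,C>0$ depend only on $\sigma$. In the infinite plane the last term is absent. Inequality \eqref{intro} also yields incompressibility in the thermodynamic limit. It shows that one added electron reverses an unbounded number of spins, and it gives, up to a logarithm, the dependence on the Zeeman energy predicted in \cite{SKKR}. See Theorem~\ref{summary}.

Our strategy is taken from Bach, Kn\"orr and Menge \cite{BKM}, who rederived the correlation estimate of \cite{Bach,GS} in two steps. They write the Coulomb potential as a positive superposition of operators $X\otimes X$, with $X$ a projection, by the Fefferman--de la Llave identity \cite{FdL,HS}. They then bound each term using nothing but necessary conditions for representability, namely the G- and P-Conditions.

Both steps have to be modified here. The characteristic function of a disc is no longer a projection once it is compressed to the Landau level. We use instead the projections $X_k$ onto the first $k$ angular momentum orbitals around a point. The operators $X_k\otimes X_k$ alone cannot reproduce the Coulomb potential, but together with the operators $X_k\otimes X_{k+1}$ they do, with positive weights. This identity, Theorem~\ref{FdL}, is the main new ingredient. In the second step we use a sharpened G-Condition, which takes into account that particle numbers are integers.

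We note that uniform gaps in a partially filled Landau level have been obtained for short-range model interactions: in \cite{NWY} for truncated Haldane pseudopotentials, and in the recent preprint \cite{OAI} for the full first pseudopotential at filling $\frac13$. Representability conditions have been applied numerically to quantum Hall systems in \cite{Boot}. We use none of these results. Our analysis concerns the projected model \eqref{HN} with two spin states. Landau level mixing and a larger number of components, as in graphene, are not treated.

\section{Fock Space and Projected Densities}

We treat the torus, $M\in\N$, together with the plane, which we label by $M=\infty$.

\subsection{Orbitals in the Lowest Landau Level}

In the Landau gauge, the lowest Landau level of the plane is identified with $\fh_\infty:=L^2(\R)$. For $q\in\R^2$ we always write $x:=|q|^2/2$. The compression of the plane wave with wave vector $q$ to the Landau level is $e^{-x/2}U_q$, where
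\begin{equation}\label{Weyl}
(U_qf)(t):=e^{iq_1t-iq_1q_2/2}f(t-q_2),\qquad U_qU_p=e^{iq\wedge p/2}\,U_{q+p},
\end{equation}
and $q\wedge p:=q_1p_2-q_2p_1$. The angular momentum orbitals are the Hermite functions $e_m$, $m\ge0$. In terms of the lowering operator, $ae_m=\sqrt m\,e_{m-1}$, one has $U_q=\exp(\zeta a^*-\bar\zeta a)$ with $\zeta=(q_2+iq_1)/\sqrt2$.

Let $L_m$ be the Laguerre polynomials, which are orthonormal for $e^{-x}\dd x$, and put
\[
u_0:=0,\qquad u_k:=L_0+\dots+L_{k-1}=L^{(1)}_{k-1}.
\]
We need the standard formulas (see \cite[Ch.~1]{Fol})
\begin{equation}\label{matrix}
\la e_m,U_qe_m\ra=e^{-x/2}L_m(x),\qquad |\la e_k,U_qe_{k-1}\ra|^2=\frac xk\,e^{-x}u_k(x)^2 ,
\end{equation}
and the following consequence of Mehler's formula,
\begin{equation}\label{Mehler}
\sum_{m,n\ge0}2^{-m-n}\,|\la e_m,U_qe_n\ra|^2=\tfrac43\,e^{-x/3}.
\end{equation}

For $M<\infty$ let $\kappa:=\sqrt{2\pi/M}$, $\Lambda^*:=\kappa\Z^2$ and $\Lambda:=M\Lambda^*$. The torus is $\R^2/\Lambda$, and $\Lambda^*$ is its reciprocal lattice. Its lowest Landau level is identified with the space $\fh_M\cong\C^M$ of functions on $\kappa\Z/M\kappa\Z$, with $\|f\|^2=\kappa\sum_t|f(t)|^2$. For $q\in\Lambda^*$ the compressed plane wave is again $e^{-x/2}U_q$, with $U_q$ given by \eqref{Weyl}. For $R=M\kappa(j_1,j_2)\in\Lambda$, the operator $U_R$ on $\fh_M$ is the scalar $\chi(R):=(-1)^{Mj_1j_2}$. As $q$ runs through representatives of $\Lambda^*/\Lambda$, the matrices $M^{-1/2}U_q$ form an orthonormal basis for the Hilbert--Schmidt norm $\|\cdot\|_2$.

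We abbreviate
\begin{align*}
\int\dd q&:=\frac1M\sum_{q\in\Lambda^*},& \int\dd z&:=\int_{\R^2/\Lambda}\frac{\dd^2z}{2\pi}&&(M<\infty),\\
\int\dd q&:=\int_{\R^2}\frac{\dd^2q}{2\pi},& \int\dd z&:=\int_{\R^2}\frac{\dd^2z}{2\pi}&&(M=\infty).
\end{align*}
For a Schwartz function $f$ and $M<\infty$, define $\theta f\in\fh_M$ by $\theta f(t):=\sum_{j\in\Z}f(t+jM\kappa)$. For $M=\infty$ let $\theta f:=f$. The $m$-th orbital around $z$ and the associated rank-one operator are
\[
\theta_m(z):=\theta U_ze_m,\qquad E_m(z):=|\theta_m(z)\ra\la\theta_m(z)| .
\]
The torus case of the next lemma is a version of Janssen's representation \cite{Jan}.

\begin{lem}
For all $M\le\infty$,
\begin{equation}\label{Em}
E_m(z)=\int\dd q\;e^{-iq\wedge z}e^{-x/2}L_m(x)\,U_q,\qquad \int\dd z\,E_m(z)=1 .
\end{equation}
For $M<\infty$, Schwartz functions $f,g$, and $q\in\Lambda^*$,
\begin{equation}\label{Poisson}
\theta U_qf=U_q\theta f,\qquad \la\theta f,\theta g\ra=\sum_{R\in\Lambda}\chi(R)\,\la f,U_Rg\ra .
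\end{equation}
\end{lem}

\begin{proof}
The first identity in \eqref{Poisson} holds because $M\kappa^2=2\pi$. The second is Poisson summation in $t$, applied to
$\la\theta f,\theta g\ra=\kappa\sum_{j\in\Z}\sum_{t\in\kappa\Z}\overline{f(t)}\,g(t-jM\kappa)$.
Expanding in the basis $M^{-1/2}U_q$ and using \eqref{Poisson}, we get
\[
|\theta f\ra\la\theta f|=\frac1M\sum_{q\in\Lambda^*/\Lambda}\ \sum_{R\in\Lambda}\la f,(U_qU_{-R})^*f\ra\,U_qU_{-R}=\int\dd q\,\la f,U_q^*f\ra\,U_q .
\]
For $M=\infty$ the resulting identity is the inversion formula for the Weyl transform. The choice $f=U_ze_m$ gives the first part of \eqref{Em}, since $U_z^*U_qU_z=e^{iq\wedge z}U_q$. The second part follows by integration for $M<\infty$. For $M=\infty$ it is the coherent state resolution of the identity.
\end{proof}

\subsection{Fock Space and Charge Operators}

Write $\fh=\fh_M$. We describe states relative to the filled spin-up level. The states with $n_+$ spin-down electrons and $n_-$ spin-up holes form the sector
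\[
\cF^{(n_+,n_-)}:=\textstyle\bigwedge^{n_+}\fh\otimes\bigwedge^{n_-}\fh,\qquad Q:=n_+-n_-,\qquad K:=\min\{n_+,n_-\}.
\]
The Fock space is the orthogonal sum of all sectors. For a bounded operator $A$ on $\fh$ with transpose $A^T$, we define
\[
\rho(A):=\dd\Gamma(A)\otimes1-1\otimes\dd\Gamma(A^T),\qquad
\cN(A):=\dd\Gamma(A)\otimes1+1\otimes\dd\Gamma(A^T),
\]
where $\dd\Gamma(A)=\sum_iA^{(i)}$. These operators are bounded on each sector, and
\[
\rho(A)^*=\rho(A^*),\quad [\rho(A),\rho(B)]=\rho([A,B]),\quad \rho(1)=Q,\quad \cN(1)=|Q|+2K .
\]
If $A$ is self-adjoint with trace norm $\|A\|_1<\infty$, the Pauli principle gives
\begin{equation}\label{Pauli}
\|\rho(A)\|\le\|A\|_1,\qquad\|\cN(A)\|\le2\|A\|_1 .
\end{equation}

For $M<\infty$, the particle-hole transformation of the up spins identifies $\bigwedge^N(\fh\otimes\C^2)$ with the sum of the sectors with $Q=N-M$. Thus no state is omitted. Under this identification
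\begin{equation}\label{Sz}
\rho(A)=\sum_{i=1}^NA^{(i)}-\tr_\fh A,\qquad S^z=\tfrac12(M-|Q|)-K ,
\end{equation}
where $S^z$ is the third component of the total spin.

\subsection{Hamiltonian and Ground State Energy}

The Fourier transform of $V$ is $4\pi w(x)$, where
\begin{equation}\label{w}
w(x):=\frac{\eps}{\Gamma(1+\sigma)}\,x^{\sigma-1},\qquad\text{so that}\qquad \int_0^\infty w(x)\,xe^{-x}\,\dd x=\eps .
\end{equation}
With $\rho_q:=\rho(U_q)$ we define, for all $M\le\infty$,
\begin{equation}\label{HM}
H_M:=\int_{q\ne0}\dd q\;w(x)\,e^{-x}\,\rho_q^*\rho_q .
\end{equation}
This operator preserves each sector and is bounded on it.

For $M<\infty$ the Hamiltonian \eqref{HN} reads
\[
H_M^{(N)}=\int_{q\ne0}\dd q\;w(x)\,e^{-x}\sum_{i\ne j}U_q^{(i)*}U_q^{(j)} .
\]
By \eqref{Sz}, the last sum equals $\rho_q^*\rho_q-N$ if $q\notin\Lambda$, and $\rho_q^*\rho_q-N+2NM-M^2$ if $q\in\Lambda$. Hence $H_M^{(N)}-H_M$ is an affine function of $N$, which drops out of \eqref{gap}.

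Let $E_M(Q)$ be the infimum of the spectrum of $H_M$ at charge $Q$. Since $H_M\ge0$ and $H_M$ vanishes on $\cF^{(0,0)}$, we have
\begin{equation}\label{gap2}
E_M(0)=0,\qquad \Delta_M=E_M(1)+E_M(-1).
\end{equation}

\section{Representability Conditions for Projections}

Apart from \eqref{Pauli}, the next theorem contains all the information about many-body states that enters the lower bound.

\begin{thm}\label{rep}
Let $X\le X'$ be orthogonal projections on $\fh$ such that $X'-X$ has rank one. Then, for both signs,
\begin{align}
\rho(X)^2&\ge\pm\rho(X),\label{C1}\\
\rho(X)\rho(X')&\ge0,\label{C2}\\
2\rho(X)\rho(X')&\ge\pm\rho(X+X')-\cN(X'-X).\label{C3}
\end{align}
\end{thm}

\begin{proof}
Choose an orthonormal basis of $\fh$ that diagonalizes $X$ and $X'$, and use its complex conjugate for the holes. In the corresponding occupation number basis, $\rho(X)$ and $\rho(X')$ are diagonal with integer eigenvalues $h$ and $h'$. This gives \eqref{C1}.

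Moreover, $h'-h=i_+-i_-$, where $i_\pm\in\{0,1\}$ are the numbers of particles and holes in the range of $X'-X$. Two integers that differ by at most one cannot have opposite signs, which is \eqref{C2}. Finally,
\[
2hh'=h^2+h'^2-(i_+-i_-)^2\ \ge\ \pm(h+h')-(i_++i_-),
\]
which is \eqref{C3}.
\end{proof}

\begin{rem}
Let $M<\infty$, let $\gamma$ and $\Gamma$ be the one- and two-particle density matrices of a state, and let $N_X=\rho(X)+\tr X$ be the number of electrons with orbital in the range of $X$. Then $\la N_X\ra=\tr(X\gamma)$ and $\la N_XN_{X'}\ra=\tr((X\otimes X')\Gamma)+\tr(X\gamma)$. So \eqref{C1}--\eqref{C3} are linear conditions on $(\gamma,\Gamma)$.

The G-Condition, applied to $X$ as in \cite{BKM}, states that $\la\rho(X)^2\ra\ge\la\rho(X)\ra^2$. This is quadratic in the excess charge. Condition \eqref{C1} is linear in it, as a gap requires. For $X$ of rank one, the two signs in \eqref{C1} are instances of the P- and the Q-Condition. Conditions that exploit integrality are classical \cite{Yam,YK,Dav}, and integrality is also used in \cite{FdL}. Conditions \eqref{C2} and \eqref{C3} depend on there being exactly two spin states.
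\end{rem}

\section{A Fefferman--de la Llave Identity in the Lowest Landau Level}

By \eqref{matrix}, the projection onto $e_0,\dots,e_{k-1}$ has the form factor $e^{-x/2}u_k(x)$. The decomposition announced in the introduction is therefore a statement about Laguerre polynomials.

\begin{thm}\label{FdL}
There are numbers $\alpha_k,\beta_k$ with $ck^{-2-\sigma}\le\alpha_k,\beta_k\le Ck^{-2-\sigma}$ such that, for all $x>0$,
\begin{equation}\label{dec}
w(x)=\sum_{k=1}^\infty\Big(\alpha_k\,u_k(x)^2+\beta_k\,u_k(x)u_{k+1}(x)\Big),\qquad\text{and}\qquad\sum_{k=1}^\infty k\alpha_k=\eps .
\end{equation}
\end{thm}

The mixed products cannot be dispensed with, because $w(x)\to0$ as $x\to\infty$, whereas no $u_k(x)^2$ does. We shall use that $w$ is determined, up to a factor, by the equation $(D+1-\sigma)w=0$, where $D:=x\,\dd/\dd x$. Two lemmas precede the proof. The first computes the action of $D$ on
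\[
Y_k:=u_k^2,\qquad W_k:=u_ku_{k+1},
\]
and the second solves the resulting recursion for the weights.

\begin{lem}\label{Euler}
For $k\ge1$,
\begin{align}
DY_k&=2(k-1)Y_k-2kW_{k-1},\label{DY}\\
DW_k&=(2k-1)W_k-2kY_k+2\sum_{1\le j<k}(Y_j-W_j),\label{DW}\\
2\sum_{1\le j<k}(Y_j-W_j)&=\sum_{0\le m<k}L_m^2-Y_k .\label{sumYW}
\end{align}
\end{lem}

\begin{proof}
The differentiation formula and the three-term recurrence for $L^{(1)}_{k-1}$ are \cite[\S5.1]{Sze}
\begin{equation}\label{Lag}
Du_k=(k-1)u_k-ku_{k-1},\qquad k(u_{k+1}-2u_k+u_{k-1})=-xu_k .
\end{equation}
The first of these gives \eqref{DY}. Summing $L_m^2=(u_{m+1}-u_m)^2$ over $m<k$ gives \eqref{sumYW}.

Next let $\Theta_k:=k(u_k^2-u_{k-1}u_{k+1})$. Eliminating either $u_{k+1}$ or $u_{k-1}$ by the recurrence, we find
\[
\Theta_k=kL_{k-1}^2+xW_{k-1}=kL_k^2+xW_k .
\]
Hence $\Theta_{k+1}-\Theta_k=L_k^2$. As $\Theta_1=1$, we obtain the Tur\'an type identity $\Theta_k=\sum_{m<k}L_m^2$. The differentiation formula now yields
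\[
DW_k=(2k-1)W_k-(k+1)Y_k-ku_{k-1}u_{k+1}=(2k-1)W_k-2kY_k+(\Theta_k-Y_k),
\]
and \eqref{DW} follows from \eqref{sumYW}.
\end{proof}

\begin{lem}\label{weights}
There are $\alpha_k,\beta_k$ with $ck^{-2-\sigma}\le\alpha_k,\beta_k\le Ck^{-2-\sigma}$ such that, for all $k\ge1$ and with $B_k:=\sum_{j>k}\beta_j$,
\begin{align}
(2k-1-\sigma)\alpha_k&=2k\beta_k-2B_k,\label{R1}\\
(2k-\sigma)\beta_k&=2(k+1)\alpha_{k+1}+2B_k .\label{R2}
\end{align}
\end{lem}

\begin{proof}
For $k\ge1$ and $r>0$ put
\[
f_k(r):=\frac{2k\,(2kr+\sigma)}{(2k-1-\sigma)(2k+2-\sigma+2r)} .
\]
The function $f_k$ is increasing, $f_k(r)/r$ is decreasing, and
\[
\omega_k:=\frac{f_k(\sigma)}{\sigma}=\frac{4k^2+2k}{4k^2+2k-(1+\sigma)(2+\sigma)}
\]
satisfies $1<\omega_k\le1+Ck^{-2}$. Therefore $\sigma\le f_k(r)\le\omega_kr$ for all $r\ge\sigma$. It follows that, for $k\ge0$, the number $f_{k+1}\circ\dots\circ f_n(\sigma)$ increases with $n$ and is at most $\sigma\prod_{j>k}\omega_j$. Its limit $r_k$ obeys
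\[
r_k=f_{k+1}(r_{k+1}),\qquad\sigma\le r_k\le\sigma+\frac C{k+1}.
\]

Set $B_0:=1$ and, for $k\ge1$,
\[
B_k:=\frac{(2k-\sigma)B_{k-1}}{2k+2-\sigma+2r_k},\qquad
\beta_k:=B_{k-1}-B_k=\frac{2(1+r_k)}{2k-\sigma}B_k,\qquad
\alpha_k:=\frac{r_{k-1}B_{k-1}}k .
\]
All these numbers are positive. Since $B_k/B_{k-1}=1-(1+\sigma)/k+O(k^{-2})$, the sequence $k^{1+\sigma}B_k$ has a finite positive limit. This proves the bounds on $\alpha_k$ and $\beta_k$, and it shows that $B_k=\sum_{j>k}\beta_j$.

Equation \eqref{R2} holds because $(k+1)\alpha_{k+1}=r_kB_k$. By $r_{k-1}=f_k(r_k)$, both sides of \eqref{R1} equal $2(2kr_k+\sigma)B_k/(2k-\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{FdL}]
Take the weights of Lemma~\ref{weights} and let
\begin{equation}\label{Fn}
F_n:=\sum_{k=1}^n(\alpha_kY_k+\beta_kW_k).
\end{equation}
As $U_q$ is unitary, \eqref{matrix} implies
\begin{equation}\label{pointwise}
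L_m(x)^2\le e^x,\qquad u_k(x)^2\le k\,e^x/x .
\end{equation}
So $F_n$ converges locally uniformly on $(0,\infty)$ to a function $F$.

We expand $(D+1-\sigma)F_n$ by \eqref{DY} and \eqref{DW}, recalling that $W_0=0$. For $1\le k\le n$, the coefficients of $Y_k$ and $W_k$ are, respectively,
\begin{gather*}
(2k-1-\sigma)\alpha_k-2k\beta_k+2(B_k-B_n),\\
(2k-\sigma)\beta_k-2(k+1)\alpha_{k+1}\mathbf 1_{k<n}-2(B_k-B_n).
\end{gather*}
With \eqref{R1}, \eqref{R2} and \eqref{sumYW} this leaves
\begin{align*}
(D+1-\sigma)F_n&=2(n+1)\alpha_{n+1}W_n-2B_n\sum_{k=1}^n(Y_k-W_k)\\
&=2(n+1)\alpha_{n+1}W_n+B_n\Big(Y_{n+1}-\sum_{m=0}^nL_m^2\Big).
\end{align*}
By \eqref{pointwise} the right side is $O(n^{-\sigma})$, locally uniformly. Hence $F$ is differentiable and $(D+1-\sigma)F=0$. Thus $F$ is a multiple of $w$.

Finally, $\int_0^\infty u_ku_l\,xe^{-x}\dd x=k\delta_{kl}$. The series therefore converges in $L^1(xe^{-x}\dd x)$, and
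\[
\int_0^\infty F(x)\,xe^{-x}\,\dd x=\sum_{k\ge1}k\alpha_k>0 .
\]
After multiplying all weights by one positive constant we have $F=w$. Then \eqref{w} gives $\sum_kk\alpha_k=\eps$.
\end{proof}

From now on $\alpha_k$, $\beta_k$ and $F_n$ refer to this normalization.

\section{Correlation Inequality from the Representability Conditions}

We now combine Theorems~\ref{rep} and \ref{FdL}.

\begin{thm}\label{lower}
For all $M\le\infty$ and on every sector $\cF^{(n_+,n_-)}$,
\begin{equation}\label{LB}
H_M\ \ge\ \eps|Q|+\sum_{k=1}^\infty\beta_k\big(k|Q|-K\big)_+-C|Q|^{1+\sigma}M^{-\sigma}.
\end{equation}
\end{thm}

The energy is split into a Main Part, which contains the small discs in \eqref{dec}, and a Remainder. They are estimated in Lemmas~\ref{MP} and \ref{Rem}, and the proof is completed at the end of the section. For $M=\infty$, all terms containing a negative power of $M$ or of $e^M$ are zero.

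\subsection{Preparation}

Fix a normalized $\Psi\in\cF^{(n_+,n_-)}$ and write $\la\cdot\ra$ for its expectation. For a function $f$ of $x$, let
\[
\cE[f]:=\int_{q\ne0}\dd q\;f(x)\,e^{-x}\,\|\rho_q\Psi\|^2 .
\]
This is a positive linear functional. It is finite on polynomials, because $\|\rho_q\Psi\|\le n_++n_-$, and $\cE[w]=\la H_M\ra$. We also set
\[
X_k(z):=\sum_{m<k}E_m(z).
\]

\begin{lem}\label{average}
For $m,m'\ge0$ and $k,l\ge1$,
\begin{gather}
\int\dd z\,\la\rho(X_k(z))\ra=kQ,\qquad\int\dd z\,\la\cN(E_m(z))\ra=|Q|+2K,\label{av1}\\
\int\dd z\,\la\rho(E_m(z))\rho(E_{m'}(z))\ra=\cE[L_mL_{m'}]+\frac{Q^2}M,\label{av2}\\
\int\dd z\,\la\rho(X_k(z))\rho(X_l(z))\ra=\cE[u_ku_l]+\frac{kl\,Q^2}M .\label{av3}
\end{gather}
\end{lem}

\begin{proof}
The second identity in \eqref{Em} gives \eqref{av1}. The integrals converge absolutely since $E_m(z)\ge0$. The first identity in \eqref{Em} gives
\[
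\rho(E_m(z))\Psi=\int\dd q\;e^{-iq\wedge z}e^{-x/2}L_m(x)\,\rho_q\Psi ,
\]
so that \eqref{av2} is Plancherel's theorem. On the torus, the term $q=0$ contributes $Q^2/M$ because $L_m(0)=1$ and $\rho_0=Q$. Summation over $m<k$ and $m'<l$ gives \eqref{av3}.
\end{proof}

In the plane the $X_k(z)$ are projections. On the torus this is true up to exponentially small errors, as long as $k$ is not too large.

\begin{lem}\label{ortho}
There is an $M_0$ such that, for $M_0\le M<\infty$ and every $z$, there are orthonormal vectors $\varphi_m(z)\in\fh_M$, $0\le m\le M/2$, with
\[
\|\varphi_m(z)-\theta_m(z)\|\le CMe^{-M/6}.
\]
\end{lem}

\begin{proof}
By \eqref{Poisson}, the Gram matrix of the vectors $\theta_m(z)$ is
\begin{equation}\label{Gram}
J_{mn}:=\la\theta_m(z),\theta_n(z)\ra=\sum_{R\in\Lambda}\chi(R)\,e^{iR\wedge z}\,\la e_m,U_Re_n\ra .
\end{equation}
For $R=M\kappa j$ with $j\in\Z^2$ we have $|R|^2/2=\pi M|j|^2$. For $m,n\le M/2$, \eqref{Mehler} thus gives
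\[
|J_{mn}-\delta_{mn}|\le C\,2^{M/2}\sum_{j\ne0}e^{-\pi M|j|^2/6}\le Ce^{-M/6},
\]
because $\frac\pi6-\frac{\ln2}2>\frac16$. Restricted to these indices, the matrix satisfies $\|J-1\|\le CMe^{-M/6}$, which is at most $\frac12$ for large $M$. The vectors $\varphi_m:=\sum_n(J^{-1/2})_{nm}\theta_n$ are orthonormal, and $\|\varphi_m-\theta_m\|\le\|1-J^{1/2}\|\le\|1-J\|$.
\end{proof}

\begin{defn}
For $n\ge1$ and $F_n$ as in \eqref{Fn}, the Main Part and the Remainder are
\[
T_{\rm MP}(n):=\cE[F_n],\qquad T_{\rm R}(n):=\cE[w-F_n].
\]
Their sum is $\la H_M\ra$.
\end{defn}

\subsection{Estimation of the Remainder}

\begin{lem}\label{Rem}
If $M<\infty$ and $1\le n\le M$, then $T_{\rm R}(n)\ge-CMn^{-1-\sigma}$. If $M=\infty$, then $T_{\rm R}(n)\ge-C(n_++n_-)^2\,n^{-1-\sigma}$.
\end{lem}

\begin{proof}
We have $u_ku_{k+1}\ge-\frac14(u_{k+1}-u_k)^2=-\frac14L_k^2$. Theorem~\ref{FdL} and monotone convergence give
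\begin{equation}\label{tail}
T_{\rm R}(n)\ge-\frac14\sum_{k>n}\beta_k\,\cE[L_k^2].
\end{equation}
In the plane, $\cE[L_k^2]\le(n_++n_-)^2\int_0^\infty L_k^2e^{-x}\dd x=(n_++n_-)^2$, and the claim follows.

On the torus we use \eqref{av2} and \eqref{Pauli}, and then Parseval's identity for \eqref{Gram}. Together with \eqref{Mehler} this yields
\[
\cE[L_k^2]\le\int\dd z\,\|\theta_k(z)\|^4=M\sum_{R\in\Lambda}|\la e_k,U_Re_k\ra|^2
\le M\sum_{j\in\Z^2}\min\Big\{1,\ \tfrac43\,4^k e^{-\pi M|j|^2/3}\Big\}.
\]
There are at most $C(1+k/M)$ points with $|j|^2<4k/M$. For the other points, $4^k\le 2^{M|j|^2/2}$, so their contribution to the sum is bounded by a constant. Hence $\cE[L_k^2]\le C(M+k)$. Inserting this and $\beta_k\le Ck^{-2-\sigma}$ into \eqref{tail} proves the claim.
\end{proof}

\subsection{Estimation of the Main Part}

\begin{lem}\label{MP}
Let $M_0\le M\le\infty$ and $1\le n\le M/2$. Then
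\[
T_{\rm MP}(n)\ge\sum_{k=1}^n\Big(k\alpha_k|Q|+\beta_k\big(k|Q|-K\big)_+\Big)-C\,n^{1-\sigma}\frac{Q^2}M-Ce^{-M/7}.
\]
\end{lem}

\begin{proof}
Let $k\le n$. We claim that, for every $z$, the operators $X=X_k(z)$ and $X'=X_{k+1}(z)$ satisfy
\begin{align*}
\la\rho(X)^2\ra&\ge\pm\la\rho(X)\ra-\delta,\\
\operatorname{Re}\la\rho(X)\rho(X')\ra&\ge-\delta,\\
2\operatorname{Re}\la\rho(X)\rho(X')\ra&\ge\pm\la\rho(X+X')\ra-\la\cN(E_k(z))\ra-\delta,
\end{align*}
where $\delta=0$ in the plane and $\delta=CM^3e^{-M/6}$ on the torus.

In the plane this is Theorem~\ref{rep}. On the torus we apply that theorem to the projections $\sum_{m<k}|\varphi_m(z)\ra\la\varphi_m(z)|$ and $\sum_{m\le k}|\varphi_m(z)\ra\la\varphi_m(z)|$. By Lemma~\ref{ortho}, they differ from $X$ and $X'$ by at most $CM^2e^{-M/6}$ in trace norm. All four operators have trace norm at most $CM$. The claim now follows from \eqref{Pauli}.

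We choose the sign of $Q$ and integrate over $z$. On the torus the integrated error is $M\delta\le Ce^{-M/7}$. The third inequality produces the term $(2k+1)|Q|-(|Q|+2K)=2(k|Q|-K)$. By Lemma~\ref{average} we thus obtain
\begin{align}
\cE[u_k^2]&\ge k|Q|-\frac{k^2Q^2}M-Ce^{-M/7},\label{EY}\\
\cE[u_ku_{k+1}]&\ge\big(k|Q|-K\big)_+-\frac{k(k+1)Q^2}M-Ce^{-M/7}.\label{EW}
\end{align}
Multiply \eqref{EY} by $\alpha_k$ and \eqref{EW} by $\beta_k$, and sum over $k\le n$. The assertion follows from $\alpha_k,\beta_k\le Ck^{-2-\sigma}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
For $M=\infty$, let $n\to\infty$ in Lemmas~\ref{Rem} and \ref{MP}, and use $\sum_kk\alpha_k=\eps$.

Let $M<\infty$. The first two terms on the right side of \eqref{LB} add up to at most $|Q|\sum_kk(\alpha_k+\beta_k)$. If $Q=0$, $M<M_0$, or $|Q|>M/2$, the right side is therefore nonpositive for $C$ large enough, and $H_M\ge0$ suffices.

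In the remaining case take $n:=\lfloor M/(2|Q|)\rfloor$, so that $M/(4|Q|)\le n\le M/(2|Q|)$. Extending the sum in Lemma~\ref{MP} to all $k$ costs at most $C|Q|n^{-\sigma}$. The total error is at most
\[
C\Big(|Q|n^{-\sigma}+n^{1-\sigma}\frac{Q^2}M+Mn^{-1-\sigma}+e^{-M/7}\Big)\le C|Q|^{1+\sigma}M^{-\sigma}.\qedhere
\]
\end{proof}

\section{Skyrmion Trial States}

This section shows that the constant $\eps$ in Theorem~\ref{lower} is optimal. The trial states are the Slater determinants of \cite{FBCM}, with a truncated version of the profile in \cite{MFB}. Identity \eqref{Bog} below is an operator form of the Belavin--Polyakov argument, cf.\ \cite{Pas}. We only add error bounds and the transfer to the torus. Constants $C_Q$ may depend on $Q$.

\begin{thm}\label{upper}
Let $Q\ne0$ and let $\lambda\ge2$ be an integer. For $M=\infty$ and for all large $M$ there are normalized states $\Psi_M$ of charge $Q$ with $\la\Psi_M,K\Psi_M\ra\le C_Q\lambda\ln\lambda$ and
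\[
\lim_{M\to\infty}\la\Psi_M,H_M\Psi_M\ra=\la\Psi_\infty,H_\infty\Psi_\infty\ra\le\eps|Q|+C_Q\lambda^{-\sigma}.
\]
\end{thm}

\begin{proof}
Let $\gamma_0$ be the projection onto the spin-up subspace of $\fh\otimes\C^2$. Let $\gamma$ be an orthogonal projection such that $G:=\gamma-\gamma_0$ has finite rank. The corresponding Slater determinant $\Psi$ has charge $\tr G$ and lies in a finite sum of sectors. By Wick's theorem, $\|\rho_q\Psi\|^2=|\tr(GU_q)|^2+\|(1-\gamma)U_q\gamma\|_2^2$. Since $\rho_q$ is normal, we may average this formula over $q$ and $-q$. As $U_q$ commutes with $\gamma_0$, the result is
\begin{equation}\label{Wick}
\|\rho_q\Psi\|^2=|\tr(GU_q)|^2+\tfrac12\|[U_q,G]\|_2^2 .
\end{equation}
Replacing $\gamma$ by $1-\gamma$ and interchanging the spins leaves \eqref{Wick} unchanged and interchanges $n_+$ and $n_-$. We may therefore assume that $Q=-p<0$.

\smallskip
\emph{a) The state in the plane.} Let $n:=\lambda^{p+1}$ and $\tau_m:=(1-m/n)_+$. Define $c_m,s_m\ge0$ by $c_m^2+s_m^2=1$ and
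\[
c_m=0\quad(m<p),\qquad\frac{s_m}{c_m}=\lambda^{p/2}\binom mp^{-1/2}\tau_m\quad(m\ge p).
\]
Then $s_m$ is nonincreasing and vanishes for $m\ge n$. The vectors
\[
\psi_m:=c_m\,e_m\otimes{\uparrow}+s_m\,e_{m-p}\otimes{\downarrow}\quad(m\ge p),\qquad
\psi_m^\perp:=s_m\,e_m\otimes{\uparrow}-c_m\,e_{m-p}\otimes{\downarrow}\quad(m\ge0)
\]
form an orthonormal basis of $\fh_\infty\otimes\C^2$. Let $\gamma$ project onto the span of the $\psi_m$. Then $G$ involves only the orbitals $e_0,\dots,e_n$, and $\tr G=-p$. From $\binom mp\ge(m/p)^p$ for $m\ge p$ we get
\begin{equation}\label{sm}
s_m^2\le\min\{1,(p\lambda/m)^p\}\le p\lambda/m\qquad(m\ge1).
\end{equation}
Hence $\la K\ra=\sum_{m=p}^ns_m^2\le C_Q\lambda\ln\lambda$.

\smallskip
\emph{b) The exchange term.} Duhamel's formula gives $\|[U_q,G]\|_2\le\|[\zeta a^*-\bar\zeta a,G]\|_2$. The square of the right side has the angular average $2x\|[a,G]\|_2^2$. By \eqref{w}, the second term in \eqref{Wick} thus contributes at most $\eps\|[a,G]\|_2^2$ to the energy.

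Up to signs, the nonzero matrix elements of $[a,G]=[a,\gamma]$ are
\begin{align*}
\eta_m&:=\la\psi_{m-1}^\perp,a\psi_m\ra=\sqrt m\,s_{m-1}c_m-\sqrt{m-p}\;c_{m-1}s_m&&(m\ge p),\\
\xi_m&:=\la\psi_{m-1},a\psi_m^\perp\ra=\sqrt m\,c_{m-1}s_m-\sqrt{m-p}\;s_{m-1}c_m&&(m>p).
\end{align*}
With $\xi_p:=0$ we have $\eta_m^2-\xi_m^2=p(s_{m-1}^2-s_m^2)$ for all $m\ge p$. Summation gives
\begin{equation}\label{Bog}
\|[a,G]\|_2^2=p+2\sum_{m>p}\xi_m^2 .
\end{equation}
For $m>p$ our choice of the profile yields
\[
\xi_m=c_mc_{m-1}\sqrt m\;\lambda^{p/2}\binom mp^{-1/2}(\tau_m-\tau_{m-1}),
\]
and $\binom mp\ge m$. So $\sum_m\xi_m^2\le\lambda^p/n=1/\lambda$, and the exchange term is at most $\eps(p+2/\lambda)$.

\smallskip
\emph{c) The direct term.} We have $\tr(GU_q)=-f(x)$, where
\[
f(x):=\sum_{m\ge0}d_m\,e^{-x/2}L_m(x),\qquad d_m:=s_m^2-s_{m+p}^2\ge0,\qquad\sum_{m\ge0}d_m=p .
\]
We claim that $s_{m-1}^2-s_m^2\le C_Q/\lambda$ for all $m\ge1$. The difference vanishes for $m<p$, and for $m>n/2$ the claim follows from \eqref{sm}. For $p\le m\le n/2$ put $y_m:=c_m^2/s_m^2$. Then $y_m\le4(m/\lambda)^p$ and
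\[
\frac{y_{m-1}}{y_m}=\Big(1-\frac pm\Big)\frac{\tau_m^2}{\tau_{m-1}^2}\ge1-\frac{p+2}m .
\]
Consequently,
\[
s_{m-1}^2-s_m^2\le\frac{y_m-y_{m-1}}{1+y_m}\le\frac{p+2}m\min\{1,y_m\}\le\frac{p+2}m\,y_m^{1/p}\le\frac{4(p+2)}\lambda .
\]
It follows that $d_m\le C_Q/\lambda$ and $\int_0^\infty f^2\dd x=\sum_md_m^2\le C_Q/\lambda$. Also $|f|\le p$ by \eqref{pointwise}. The first term in \eqref{Wick} therefore contributes at most
\[
\int_0^\infty wf^2\,\dd x\le p^2\int_0^{1/\lambda}w\,\dd x+\frac{C_Q}\lambda\,w(1/\lambda)\le C_Q\lambda^{-\sigma}.
\]

\smallskip
\emph{d) The torus.} For $M\ge\max\{M_0,2n\}$, replace $e_0,\dots,e_n$ in $G$ by the orthonormal vectors $\varphi_m=\varphi_m(0)$ of Lemma~\ref{ortho}. This defines a Slater determinant $\Psi_M$ with the same charge and the same $\la K\ra$. The right side of \eqref{Wick} equals
\[
|\tr(GU_q)|^2+\tr G^2-\tr(GU_q^*GU_q).
\]
It is a fixed polynomial in the numbers $\la\varphi_m,U_q\varphi_{m'}\ra$, $m,m'\le n$, and their conjugates, and hence bounded uniformly in $q$ and $M$. By Lemma~\ref{ortho}, \eqref{Poisson} and \eqref{Mehler},
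\[
\la\varphi_m,U_q\varphi_{m'}\ra-\la e_m,U_qe_{m'}\ra\longrightarrow0\qquad(M\to\infty),
\]
uniformly for $q\in\Lambda^*$ in bounded sets. The regions $|q|\le\delta$ and $|q|\ge1/\delta$ contribute $O(\delta^{2\sigma})$ to \eqref{HM}, uniformly in $M$. On the remaining annulus the Riemann sums converge to the integral. This proves the convergence of the energies.
\end{proof}

\section{Summary}

For $Q\ne0$ and $k\ge1+2K/|Q|$ we have $(k|Q|-K)_+\ge k|Q|/2$. Since $\beta_k\ge ck^{-2-\sigma}$, it follows that
\[
\sum_{k\ge1}\beta_k\big(k|Q|-K\big)_+\ge c\,|Q|\Big(\frac{|Q|}{|Q|+K}\Big)^\sigma .
\]
Thus Theorem~\ref{lower} implies \eqref{intro}. We collect the consequences of \eqref{intro} and Theorem~\ref{upper}. In the last of them, $\Delta_M(g)$ denotes the gap \eqref{gap} for the Hamiltonian $H_M^{(N)}-gS^z$ with Zeeman energy $g$.

\begin{thm}\label{summary}
Let $0<\sigma<1$.
\begin{itemize}
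\item[i)] For every $Q\in\Z$,
\[
\lim_{M\to\infty}E_M(Q)=E_\infty(Q)=\eps|Q| .
\]
For $Q\ne0$ the infimum $E_\infty(Q)$ is not attained.
\item[ii)] If $M\to\infty$ and $(M+Q)/M\to\nu\in[0,2]$, then
\[
\liminf\frac{E_M(Q)}M\ge\eps|\nu-1|-C|\nu-1|^{1+\sigma}.
\]
Thus the energy per flux quantum has a cusp at $\nu=1$.
\item[iii)] Fix $Q\ne0$, and let $S_M$ be the largest total spin of a ground state of $H_M^{(M+Q)}$. Then $\frac12(M-|Q|)-S_M\to\infty$ as $M\to\infty$.
\item[iv)] For $0<g\le\frac12$,
\[
c\,g^{\frac\sigma{1+\sigma}}\le\liminf_{M\to\infty}\Delta_M(g)-2\eps\le\limsup_{M\to\infty}\Delta_M(g)-2\eps\le C\big(g|\ln g|\big)^{\frac\sigma{1+\sigma}}.
\]
\end{itemize}
\end{thm}

\begin{proof}
i) The lower bounds follow from \eqref{intro}. The upper bounds follow from Theorem~\ref{upper} by letting $\lambda\to\infty$. For $Q\ne0$, \eqref{intro} shows that $H_\infty-\eps|Q|$ is strictly positive on each sector, so it has no kernel.

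ii) This is \eqref{intro}, divided by $M$.

iii) The Hamiltonian commutes with spin rotations, so there is a ground state with $S^z=S_M$. By \eqref{Sz} it has $K=\frac12(M-|Q|)-S_M$. Now \eqref{intro} and i) force $K\to\infty$.

iv) Up to the constant $-gM/2$, the Zeeman term equals $g(K+|Q|/2)$. With this normalization, the ground state energy at $Q=0$ remains zero. For $Q=\pm1$, the lower bound follows from \eqref{intro} and
\[
\inf_{K\ge0}\Big\{c\,(1+K)^{-\sigma}+g\big(K+\tfrac12\big)\Big\}\ge c'g^{\frac\sigma{1+\sigma}} .
\]
The upper bound is Theorem~\ref{upper} with $\lambda=\lceil(g|\ln g|)^{-1/(1+\sigma)}\rceil$.
\end{proof}

Theorem~\ref{main} follows from part i) and \eqref{gap2}.

\begin{rem}
For the Coulomb interaction the exponent in iv) is $\frac13$. The prediction of \cite{SKKR} is of order $(g|\ln g|)^{1/3}$. Our lower bound gives this power of $g$ but misses the logarithm.
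\end{rem}

\end{document}
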